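\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand\RR{\mathbb R}
\newcommand\ZZ{\mathbb Z}
\newcommand\EE{\mathbb E}
\newcommand\dist{\operatorname{dist}}
\numberwithin{equation}{section}

\begin{document}
\title{Bounded Orthonormal Bases and Spectral Windows\\ on Compact Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that, on every smooth compact Riemannian manifold without boundary, the Laplace eigenfunctions with frequencies in $(\lambda,\lambda+W]$ span a space with a uniformly bounded orthonormal basis, provided $W\geq(\log\lambda)^{2+\epsilon}$. We also show that no choice of $W=o(\log\lambda)$ has this property on all manifolds.
\end{abstract}

\section{Introduction}

Let $(M,g)$ be a smooth compact connected Riemannian manifold of dimension $n\geq2$, without boundary. Let $\Delta\geq0$ be its Laplace--Beltrami operator. For a bounded interval $I$, let $E(I)$ be the space spanned by the real eigenfunctions of $\sqrt\Delta$ with eigenvalues in $I$. Our aim is to find out how short the window $I$ may be, if $E(I)$ is to have an orthonormal basis whose elements are bounded independently of $I$. For round spheres it has very recently been shown that windows of bounded length suffice \cite{HWZZ,UB}. We treat arbitrary $M$, where the answer turns out to be different.

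We first recall what chance alone provides. If $V$ has the orthonormal basis $\{f_i\}$, put $K_V(x)=\sum_i|f_i(x)|^2$. By H\"ormander's theorem \cite{Ho}, for $\lambda\geq1$ and $0\leq W\leq\sqrt\lambda$,
\begin{equation}\label{weyl}
K_{E(\lambda,\lambda+W]}(x)=\frac{|S^{n-1}|}{(2\pi)^n}\,W\lambda^{n-1}+O(\lambda^{n-1}),
\end{equation}
uniformly in $x$. So, once $W$ exceeds a certain constant, a random unit vector of $E(\lambda,\lambda+W]$ has bounded variance at each point. As there are polynomially many points to control, a random orthonormal basis is bounded by $C\sqrt{\log\lambda}$ (see \cite{BL}). The problem is to remove this factor.

Our two results are Theorems \ref{main1} and \ref{main2}. The first says that, on every $M$ and for every $\epsilon>0$, the factor can be removed as soon as
\[ W\geq(\log\lambda)^{2+\epsilon}. \]
In particular, $L^2(M)$ has a uniformly bounded real orthonormal basis, each element of which has its spectrum in an interval of polylogarithmic length. The second says that, given any $W=o(\log\lambda)$, every closed surface carries a smooth metric for which the factor cannot be removed. It also shows that, for windows of bounded length, $\sqrt{\log\lambda}$ cannot be replaced by any function of smaller order valid for all metrics.

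Thus the theorem for spheres does not extend to general manifolds, and the shortest length which works on all manifolds is polylogarithmic. We do not determine its exact order, which lies between $\log\lambda$ and $(\log\lambda)^{2+\epsilon}$.

Three points require attention.

\medskip\noindent
1. Plane waves are bounded, but their analogues on $M$ form caustics. We must therefore cut them off along their rays, and this spreads their spectrum. To lose as little as possible, we cut the rays only at the boundaries of a fixed partition of the unit cosphere bundle, and we use a Whitney decomposition of the window (Lemma \ref{line}).

\medskip\noindent
2. These waves do not span the window, and we know nothing about the functions they miss. We can absorb those functions at random, but only if they make up at most a fraction $C/\log\lambda$ of $K_V(x)$ at \emph{every} point $x$ (Lemma \ref{mix}). For this reason all our cuts are made transversally to the fibres of the cosphere bundle.

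\medskip\noindent
3. In the other direction, we show that a bounded function cannot have a large component in a random subspace of a spectral cluster (Lemma \ref{avoid}). We then perturb the metric so that an endpoint of the window cuts a cluster along just such a subspace.

\subsection{Historical Comments}

Toth and Zelditch \cite{TZ} showed that, in the quantum completely integrable case, uniform bounds on eigenfunctions force the metric to be flat. They asked whether $S^2$ has a uniformly bounded orthonormal basis of eigenfunctions. We do not answer that question here. Random bases were estimated by VanderKam \cite{Va} on $S^2$, and by Burq and Lebeau \cite{BL} for spectral windows on general manifolds.

Bourgain \cite{Bo1,Bo2} constructed bounded bases of homogeneous holomorphic polynomials in two and three variables. Shiffman \cite{Sh}, and then Marzo and Ortega-Cerd\`a \cite{MO}, obtained bounded orthonormal systems containing a fixed proportion of a basis; the latter authors treat both sections of positive line bundles and spherical polynomials. The closest results to ours are those of He, Wang, Zhang and Zhu \cite{HWZZ}, who obtain bounded real bases of spherical harmonics on $S^n$ for $n\geq3$, and of \cite{UB}, where two harmonic degrees are combined in even dimensions and all spheres are covered. We know of no earlier construction for windows of length $o(\lambda)$ on a general manifold, and of no earlier lower bound like Theorem \ref{main2}.

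Several of our tools are borrowed. Flattening localized functions by a Fourier matrix is the method of \cite{Sh,MO}, and hiding a few bad functions among many good ones goes back to Olevskii \cite{Ol}. Local cosine bases are due to Coifman and Meyer \cite{CM}; they were used with Gevrey cutoffs on a Whitney decomposition by Israel \cite{Is}. The waves in section 3 are the progressing waves of Lax \cite{La}. The last step of Lemma \ref{avoid} is the ``low $M^*$'' argument of convex geometry \cite{PT}. That a multiple eigenvalue of $S^2$ can be split in any prescribed way was used by Colin de Verdi\`ere \cite{CdV}.

\section{Mixing and Localizing}

Functions are real unless a complex exponential or a Fourier transform is involved. We write $\Pi_V$ for the orthogonal projection onto $V$, and $\mu$ for the Riemannian measure. The following standard facts will be used; for the second and third, see \cite{Ve}.
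\begin{itemize}
\item For $\lambda\geq1$ we have $\dim E[0,2\lambda]\leq C\lambda^n$ and, by the Sobolev inequality,
\begin{equation}\label{sob}
\|f\|_{C^1}\leq C\lambda^{n+1}\|f\|_2\qquad(f\in E[0,2\lambda]).
\end{equation}
\item Fix $y\in\RR^r$. If $v$ is a uniformly distributed unit vector, then $|\langle v,y\rangle|>u|y|/\sqrt r$ with probability at most $2e^{-u^2/2}$. If $Z$ is a uniformly distributed subspace of dimension $\lceil r/2\rceil$, then $|\Pi_Zy|<|y|/2$ with probability at most $2e^{-c_*r}$, where $c_*>0$ is absolute.
\item (Sudakov's inequality.) If $K\subset\RR^r$ is bounded and $\xi$ is a standard Gaussian vector, then $K$ is covered by $\exp\big(C\rho^{-2}(\EE\sup_{y\in K}\langle y,\xi\rangle)^2\big)$ balls of radius $\rho$.
\item Say $0<\gamma<1$. There are nontrivial compactly supported functions in the Gevrey class of order $1/\gamma$. Their Fourier transforms are $O(e^{-c|t|^\gamma})$, uniformly when the supports and the Gevrey bounds are uniform.
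\end{itemize}

Our first lemma completes a system of well separated functions to a bounded basis.

\begin{lemma}\label{mix}
Say $\lambda\geq2$, and say $V=U\oplus R\subseteq E[0,2\lambda]$ is an orthogonal sum, with $\dim U\geq p$ and $\dim R\geq p$. Suppose that $U$ has an orthonormal basis which is divided into $p$ groups, possibly empty, and that each group $G$ satisfies $\sum_{u\in G}|u(x)|\leq A$ for all $x$. Then $V$ has an orthonormal basis bounded by
\[ C\left(1+A\Big(\frac{p}{\dim U}\Big)^{1/2}+\Big(\frac{\|K_R\|_\infty\log\lambda}{\dim U}\Big)^{1/2}\right), \]
where $C$ depends only on $(M,g)$.
\end{lemma}
{\bf Proof} Let $s=\lfloor\dim U/p\rfloor$, so that $ps\geq\frac12\dim U$. We first equalize the groups, as in Walker's alias method \cite{Wa}. If some group has fewer than $s$ elements, fill it up to $s$ from the largest group, and set it aside. The remaining groups are subsets of original groups, and their average size is still at least $s$. Repeating this, we obtain $p$ groups with at least $s$ elements each. They satisfy the hypothesis with $2A$ in place of $A$.

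Let $r=\dim R$. Choose a uniformly distributed orthonormal basis of $R$, and distribute its elements among the groups, at most $2r/p$ to each. If an enlarged group has $N$ elements, apply to it the orthogonal matrix
\[ N^{-1/2}\big(\cos(2\pi jk/N)+\sin(2\pi jk/N)\big)_{j,k}, \]
whose entries are at most $\sqrt{2/s}$ in size. This gives an orthonormal basis of $V$. Each of its elements has the form $f'+\alpha v$, where $f'\in U$, $\|f'\|_\infty\leq2A\sqrt{2/s}$, $v$ is a uniformly distributed unit vector of $R$, and
\[ \alpha^2\leq\min\big(1,\ 4r/(ps)\big). \]
For fixed $x$ we therefore have $|\alpha v(x)|\leq2u(K_R(x)/ps)^{1/2}$, except with probability $2e^{-u^2/2}$. Take $u^2$ to be a large multiple of $\log\lambda$. With positive probability, the inequality then holds for all basis elements at all points of a $\lambda^{-n-1}$-net of $M$ of polynomial size. By (\ref{sob}), passing from the net to $M$ costs an additive constant. This proves the lemma.

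\bigskip
From here to the end of section 3, fix $\epsilon>0$, and fix $\gamma<1$ with $\gamma(1+\epsilon/2)>1$. Let $\lambda$ be large, and put
\begin{equation}\label{param}
T=(\log\lambda)^{1+\epsilon/2},\qquad T^2\leq W\leq3T^2,\qquad I=(\lambda,\lambda+W-T).
\end{equation}
A quantity is \emph{negligible} if it is $O(\lambda^{-K})$ for every $K$; thus $e^{-cT^\gamma}$ is negligible. A family of functions is \emph{tame} if, for each $l$, their derivatives of order $l$ are bounded by a power of $\log\lambda$. If $\hat F$ is supported in $I$, let $F^{[m]}$ be the function with Fourier transform $(i\rho)^{-m}\hat F(\rho)$. Then $(F^{[m]})'=F^{[m-1]}$.

\begin{lemma}\label{line}
To each open interval $J$ with $|J|\leq1$ one can attach an orthonormal set $\mathcal F(J)\subset L^2(\RR)$, with at most $CW|J|$ elements, as follows. Write $d_J(t)=\dist(t,\RR\setminus J)$.

\noindent(a) For $F\in\mathcal F(J)$, the support of $\hat F$ lies in $I$, at distance at least $T$ from its endpoints.

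\noindent(b) For each $m\geq0$, the functions $\lambda^me^{-i\lambda t}F^{[m]}(t)$ are tame. On the set where $d_J\leq1/W$, they and their derivatives are negligible, uniformly and in $L^2$.

\noindent(c) $\sum_{F\in\mathcal F(J)}|F(t)|\leq C\sqrt W$ for all $t$.

\noindent(d) $\sum_{F\in\mathcal F(J)}|F(t)|^2\geq|I|/2\pi-CT/d_J(t)$ for $t\in J$.
\end{lemma}
{\bf Proof} By translation we may assume that $J$ is centred at $0$. Cut each half of $I$ into intervals of lengths $|I|/4,|I|/8,\ldots$, going outwards from the midpoint. Call the resulting intervals $I_j=[\rho_j,\rho_{j+1}]$, $j\in\ZZ$, and let $r_j=\frac14\min(|I_{j-1}|,|I_j|)$. Choose a real function $b$, of Gevrey order $1/\gamma$, which vanishes on $(-\infty,-1]$ and satisfies $b(s)^2+b(-s)^2=1$. By \cite{CM}, the functions
\[ \hat F_{j,k}(\rho)=\Big(\frac2{|I_j|}\Big)^{1/2}b\Big(\frac{\rho-\rho_j}{r_j}\Big)\,b\Big(\frac{\rho_{j+1}-\rho}{r_{j+1}}\Big)\cos\frac{\pi(k+\frac12)(\rho-\rho_j)}{|I_j|}\qquad(k\geq0) \]
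form an orthonormal basis of $L^2(I)$. We use the unitary Fourier transform, so that $\sum_{j,k}|F_{j,k}(t)|^2=|I|/2\pi$ for all $t$.

Multiply the two cutoff factors by $(\lambda/\rho)^m((\rho-\lambda)/W)^l$, and rescale $I_j$ to unit length. The result has uniform Gevrey bounds. Writing the cosine as a sum of two exponentials, we find that
\begin{equation}\label{humps}
\big|\partial_t^l\big(\lambda^me^{-i\lambda t}F^{[m]}_{j,k}(t)\big)\big|\leq C\,W^l|I_j|^{1/2}\exp\big(-c\,\big||I_j||t|-\pi k\big|^\gamma\big),
\end{equation}
where $C,c$ depend on $l,m$. Let $\mathcal F(J)$ consist of those $F_{j,k}$ with
\[ \pi k\leq|I_j||J|/2-T. \]
For each $j$ there are at most $|I_j||J|$ of them, and there are none unless $|I_j|\geq2T$. This gives the count and (a). If $d_J(t)\leq1/W$, then $|I_j||t|-\pi k\geq T-1$, so (b) follows from (\ref{humps}). Part (c) follows on summing (\ref{humps}) in $k$, since $\sum_j|I_j|^{1/2}\leq C\sqrt W$.

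For (d), we estimate the sum of $|F_{j,k}(t)|^2$ over the omitted indices. Those $j$ with $|I_j|\leq2T/d_J(t)$ contribute at most $C\sum|I_j|\leq CT/d_J(t)$. For any other $j$, an omitted $k$ satisfies $\pi k-|I_j||t|\geq|I_j|d_J(t)-T\geq T$, so the contribution is negligible. This completes the proof.

\section{Bounded Bases}

We need local families of phases. Let $S^*M$ be the unit cosphere bundle, and let $\sigma$ be the usual measure on a fibre $S^*_xM$. Given $(x_0,\zeta_0)\in S^*M$, choose coordinates $x=(x_1,x')$ centred at $x_0$, orthonormal at $x_0$, with $\zeta_0=dx_1$. For small $\eta\in\RR^{n-1}$, solve the eikonal equation
\[ |d_x\psi|=1,\qquad\partial_1\psi>0,\qquad\psi(0,x',\eta)=x'\cdot\eta+|\eta|^2/2, \]
and put
\[ t=\psi(x,\eta),\qquad z=\partial_\eta\psi(x,\eta). \]
At $x=0$, $\eta=0$ we have $dt=dx_1$, $d_xz=dx'$, and $\partial_\eta z$ is the identity. Hence, near that point, the following maps are diffeomorphisms, with uniform bounds:
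\begin{itemize}
\item[(i)] $(x,\eta)\mapsto(x,d_x\psi)\in S^*M$;
\item[(ii)] $x\mapsto(t,z)$, for each fixed $\eta$;
\item[(iii)] $\eta\mapsto z$, for each fixed $x$.
\end{itemize}
We may thus use either $(x,\eta)$ or $(t,z,\eta)$ as coordinates on $S^*M$. Fix $r\leq1/2$ so small that the closed set $|t|,|z|,|\eta|\leq3r$ lies in this chart.

Let $\mathcal J=|\det(d_x\psi,\partial_{\eta_1}d_x\psi,\ldots,\partial_{\eta_{n-1}}d_x\psi)|$, computed in an orthonormal frame. Then
\begin{equation}\label{jac}
dt\,dz=\mathcal J\,d\mu\quad(\eta\text{ fixed}),\qquad d\sigma=\mathcal J\,d\eta\quad(x\text{ fixed}).
\end{equation}
Differentiating the eikonal equation in $\eta$ shows that $\nabla\psi=\partial_t$ in the coordinates $(t,z)$. Therefore
\begin{equation}\label{transp}
\mathcal Ta:=2\nabla\psi\cdot\nabla a-(\Delta\psi)a=2\mathcal J^{1/2}\partial_t(\mathcal J^{-1/2}a).
\end{equation}

Next we partition $S^*M$. In the above chart, let $B$ be the set where all the linear forms $\eta_1,\ldots,\eta_{n-1}$, $x_1+\eta_1,\ldots,x_n+\eta_1$ are less than a small constant in size. We take the constant so small that $|t|,|z|,|\eta|<r$ on $B$, and that $B$ is disjoint from its image $-B$ under $\zeta\mapsto-\zeta$. Cover $S^*M$ by finitely many such sets $B_i$, each with its own chart, and let
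\[ \Omega_i=B_i\setminus\bigcup_{j<i}(B_j\cup-B_j). \]
The sets $\pm\Omega_i$ partition $S^*M$. Fix a Riemannian metric on $S^*M$ invariant under $\zeta\mapsto-\zeta$, and let $d(\omega)$ be the distance from $\omega$ to $\bigcup_i\pm\partial B_i$. Each of our linear forms depends on $\eta$, and so
\begin{equation}\label{thin}
\sigma\{\omega\in S_x^*M:d(\omega)\leq s\}\leq Cs\qquad\text{for all }x\in M,\ s>0.
\end{equation}
None of these choices depends on $\lambda$.

Now put $\delta=1/T$, and $\Omega_i'=\{\omega\in\Omega_i:d(\omega)>\delta\}$. The sets $\pm\Omega_i'$ are open, and any two of them are at distance at least $\delta$.

Choose a tame function $\theta$, with $0\leq\theta\leq1$, which is supported in $[0,1+\delta]$, equals $1$ on $[\delta,1]$, and satisfies $\sum_{k\in\ZZ}\theta(u+k)^2=1$. For $\nu\in\ZZ^{n-1}$, let
\[ w_\nu(z)=\delta^{(1-n)/2}\prod_{l=1}^{n-1}\theta\big(z_l/\delta-(1+\delta)\nu_l\big). \]
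These functions are supported in closed cubes $Z_\nu$ of side $\delta(1+\delta)$, which tile $\RR^{n-1}$. With $\Gamma=\frac{2\pi}{\lambda\delta}\ZZ^{n-1}$, the functions
\begin{equation}\label{gabor}
w_\nu(z)e^{i\lambda\eta\cdot z}\qquad(\nu\in\ZZ^{n-1},\ \eta\in\Gamma)
\end{equation}
are orthonormal in $L^2(\RR^{n-1})$.

We can now define our waves. Choose, in turn,
\begin{itemize}
\item an index $i$, a point $\eta\in\Gamma$, and $\nu\in\ZZ^{n-1}$;
\item a component $J$ of the open set $\{t:\{t\}\times Z_\nu\times\{\eta\}\subset\Omega_i'\}\subseteq(-r,r)$;
\item a function $F\in\mathcal F(J)$.
\end{itemize}
Let $\kappa_J\in C_c^\infty(J)$ be tame, with $0\leq\kappa_J\leq1$, and equal to $1$ where $d_J\geq1/W$. Put $a_0=\mathcal J^{1/2}w_\nu(z)$, so that $\mathcal Ta_0=0$. For $m\geq1$, use (\ref{transp}) to solve $\mathcal Ta_m=\Delta a_{m-1}$, with $a_m=0$ at $t=0$. The $a_m$ are tame on $|t|\leq3r$, and vanish unless $z\in Z_\nu$. With an integer $N=N(n)$ to be chosen, put
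\begin{equation}\label{wave}
\varphi=\kappa_J(t)\sum_{m=0}^Na_mF^{[m]}(t).
\end{equation}
By Lemma \ref{line}(b), $\varphi=e^{i\lambda\psi(x,\eta)}A(x)$, where $A$ is tame and
\begin{equation}\label{lead}
A=\mathcal J^{1/2}w_\nu(z)h(t)+O(\lambda^{-1}T^C),\qquad h(t)=e^{-i\lambda t}\kappa_J(t)F(t).
\end{equation}
On the support of $\varphi$, the covector $d_x\psi(x,\eta)$ lies in $\Omega_i'$.

We group the waves according to the pair $(i,\eta)$. There are at most $C(\lambda\delta)^{n-1}$ groups, each with at most $T^C$ elements. By Lemma \ref{line}(c), each group $G$ satisfies
\begin{equation}\label{group}
\sum_{\varphi\in G}|\varphi(x)|\leq C\delta^{(1-n)/2}\sqrt W.
\end{equation}

\begin{lemma}\label{spec}
If $N$ is large enough, then $\|\varphi-\Pi_{E(I)}\varphi\|_\infty\leq\lambda^{-n-1}$ for every wave $\varphi$.
\end{lemma}
{\bf Proof} Fix $\chi\in C_c^\infty(-3r,3r)$ equal to $1$ on $[-2r,2r]$. For $\tau\in\RR$ let
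\[ v(\tau)=\chi(t)\sum_{m=0}^Na_mF^{[m]}(t-\tau). \]
Then $v(0)-\varphi$ is negligible. We have
\[ (\partial_\tau^2+\Delta)\big(aF(\psi-\tau)\big)=(\Delta a)F(\psi-\tau)-(\mathcal Ta)F'(\psi-\tau). \]
Hence $(\partial_\tau^2+\Delta)v$ is the sum of $\chi(\Delta a_N)F^{[N]}(t-\tau)$ and of terms containing derivatives of $\chi$. If $|\tau|\leq r$, the latter are negligible, since $t-\tau\notin J$ on their support. The even part of $v$ has zero initial velocity, so Duhamel's formula gives
\begin{equation}\label{duh}
\big\|\cos(\tau\sqrt\Delta)v(0)-\tfrac12(v(\tau)+v(-\tau))\big\|_2\leq\lambda^{1-N}\qquad(|\tau|\leq r).
\end{equation}

By Lemma \ref{line}(a), we can convolve an indicator function with a Gevrey bump of width $T/4$ to obtain an even function $k$, which is supported in $I\cup-I$ and equals $1$ on the support of $\hat F$. Write $k(\rho)=\int\check k(\tau)\cos(\tau\rho)\,d\tau$, with $\check k$ even. Then $|\check k(\tau)|\leq CWe^{-c|T\tau|^\gamma}$, so the integral of $|\check k|$ over $|\tau|>r$ is negligible. Also $\int\check k(\tau)v(\tau)\,d\tau=v(0)$. Integrating (\ref{duh}) against $\check k$, we obtain
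\[ \|\varphi-k(\sqrt\Delta)\varphi\|_2\leq\lambda^{2-N}. \]
The same bound then holds for $f=\varphi-\Pi_{E(I)}\varphi$. Finally, $\|f\|_{C^1}\leq\lambda^{n+2}$ by (\ref{sob}), and $\|f\|_\infty\leq C\|f\|_2^{2/(n+2)}\|f\|_{C^1}^{n/(n+2)}$. The lemma follows.

\begin{lemma}\label{gram}
The Gram matrix of the waves and their complex conjugates differs from the identity by a matrix whose rows have absolute sums at most $\lambda^{-2/3}$.
\end{lemma}
{\bf Proof} Consider first two of these functions which are attached to different sets among the $\pm\Omega_i'$. On their common support, the gradients of their phases differ by at least $c\lambda\delta$. The amplitudes are tame, so integration by parts shows that the inner product is negligible.

It remains to consider two waves $\varphi,\varphi'$ with the same $i$. Let $b=1/(4n+4)$. By (i), the function $(\psi(x,\eta)-\psi(x,\eta'))/|\eta-\eta'|$ is uniformly smooth in $x$, with gradient bounded below. So the inner product is again negligible if $|\eta-\eta'|\geq\lambda^{b-1}$.

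Otherwise, use the coordinates $(t,z)$ belonging to $\eta$. In these,
\[ \lambda\psi(x,\eta)-\lambda\psi(x,\eta')=\lambda(\eta-\eta')\cdot z+O(\lambda^{2b-1}). \]
Replacing $\eta'$ by $\eta$ in the amplitude of $\varphi'$ costs $O(\lambda^{b-1}T^C)$. From (\ref{lead}) and (\ref{jac}),
\[ \langle\varphi,\varphi'\rangle=\int h\overline{h'}\,dt\int w_\nu w_{\nu'}e^{i\lambda(\eta-\eta')\cdot z}\,dz+O(\lambda^{2b-1}T^C), \]
where $h'$ is the profile belonging to $\varphi'$. By (\ref{gabor}), the main term vanishes unless $\eta=\eta'$ and $\nu=\nu'$. In that case it also vanishes if $J\neq J'$. If $J=J'$, it equals $\langle F,F'\rangle$ up to a negligible error. For given $\varphi$ there are at most $\lambda^{(n-1)b}T^C$ waves $\varphi'$ with $|\eta-\eta'|<\lambda^{b-1}$. The errors in a row therefore total $O(\lambda^{-3/4}T^C)$, as required.

\begin{lemma}\label{full}
For every $x\in M$,
\[ 2\sum_\varphi|\varphi(x)|^2\geq\frac{|S^{n-1}|}{(2\pi)^n}W\lambda^{n-1}\Big(1-\frac C{\log\lambda}\Big). \]
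\end{lemma}
{\bf Proof} Fix $i$, and say $\eta\in\Gamma$. Suppose that $\omega=(x,\eta)$ lies in $\Omega_i$, and that $d(\omega)\geq C_1\delta$, with $C_1$ large. The ball of radius $d(\omega)/2$ about $\omega$ lies in $\Omega_i'$. So, if $z\in Z_\nu$, then $t$ belongs to one of the components $J$ attached to $(i,\eta,\nu)$, and $d_J(t)\geq c\,d(\omega)\geq1/W$.

We have $T/W\leq\delta$. Thus, by (\ref{lead}) and Lemma \ref{line}(d), the sum of $|\varphi(x)|^2$ over the group $(i,\eta)$ is at least
\[ \frac{|I|}{2\pi}\,\delta^{1-n}\,\mathcal J\,q(z)\,\Theta(\omega)\,1_{\Omega_i}(\omega)-O(\lambda^{-1}T^C), \]
where
\[ q=\delta^{n-1}\sum_\nu w_\nu^2,\qquad\Theta=(1-C_2\delta/d)_+, \]
and $C_2\geq C_1$ is a constant. This bound is trivially true for the remaining $\eta$ as well.

As a function of $\eta$, the product $\mathcal Jq\Theta1_{\Omega_i}$ has Lipschitz constant at most $T^C$. We may therefore replace the sum over $\Gamma$ by $(\lambda\delta/2\pi)^{n-1}$ times an integral. By (\ref{jac}),
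\[ \sum_\varphi|\varphi(x)|^2\geq\frac{|I|\lambda^{n-1}}{(2\pi)^n}\sum_i\int_{\Omega_i\cap S_x^*M}q\,\Theta\,d\sigma-O(\lambda^{n-2}T^C). \]
Now $2\sum_i\sigma(\Omega_i\cap S_x^*M)=|S^{n-1}|$, and $0\leq q,\Theta\leq1$. In each cube $Z_\nu$ we have $q=1$ outside a set of relative measure $O(\delta)$, so (iii) gives $\int(1-q)\,d\sigma\leq C\delta$. By (\ref{thin}), $\int(1-\Theta)\,d\sigma\leq C\delta\log(1/\delta)$. Finally $|I|\geq W(1-\delta)$, and $\delta\log(1/\delta)\leq C/\log\lambda$. This completes the proof.

\begin{theorem}\label{main1}
Say $(M,g)$ is a smooth compact connected Riemannian manifold of dimension $n\geq2$, without boundary, and say $\epsilon>0$. Then there exist $C$ and $\lambda_0$ with the following property. Whenever $\lambda\geq\lambda_0$ and $W\geq(\log\lambda)^{2+\epsilon}$, the space $E(\lambda,\lambda+W]$ has a real orthonormal basis $\{f_j\}$ with $\|f_j\|_\infty\leq C$ for all $j$.
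\end{theorem}
{\bf Proof} A longer window can be cut into windows satisfying (\ref{param}), each with its own left endpoint as $\lambda$. So we may assume (\ref{param}).

Consider the real functions $\sqrt2\,{\rm Re}\,\Pi_{E(I)}\varphi$ and $\sqrt2\,{\rm Im}\,\Pi_{E(I)}\varphi$. There are at most $\lambda^{n-1}T^C$ of them. By Lemmas \ref{spec} and \ref{gram}, their Gram matrix $\mathcal G$ differs from the identity by $O(\lambda^{-2/3})$ in the norm of the largest absolute row sum. By the binomial series, so does $\mathcal G^{-1/2}$. Applying $\mathcal G^{-1/2}$, we obtain an orthonormal system in $E(I)$. Its elements differ from the functions $\sqrt2\,{\rm Re}\,\varphi$ and $\sqrt2\,{\rm Im}\,\varphi$ by at most $\lambda^{-1/2}$, uniformly on $M$.

Let $U$ be the span of this system, and let $R$ be its orthogonal complement in $E(\lambda,\lambda+W]$. By Lemma \ref{full} and (\ref{weyl}),
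\[ \dim U=\int K_U\,d\mu\geq cW\lambda^{n-1},\qquad\|K_R\|_\infty\leq\frac{CW\lambda^{n-1}}{\log\lambda}. \]
The system falls into $p\leq C(\lambda\delta)^{n-1}$ groups. By (\ref{group}), these satisfy the hypothesis of Lemma \ref{mix} with $A=C\delta^{(1-n)/2}\sqrt W$. Moreover $R$ contains $E(\lambda+W-T,\lambda+W]$, so $\dim R\geq cT\lambda^{n-1}\geq p$. All three terms in the bound of Lemma \ref{mix} are now $O(1)$, and the theorem is proved.

\section{Short Windows}

In this section $n=2$. We begin with the obstruction.

\begin{lemma}\label{avoid}
Fix $C_0\geq1$. Then there exists $C$ such that the following holds for large $\lambda$. Let $H$ be a space of continuous functions, of finite dimension $h\geq\lambda/C_0$, with
\[ K_H\leq C_0\lambda,\qquad\|f\|_3\leq C_0\lambda^{1/12}\|f\|_2\quad(f\in H). \]
Let $Y=E[\lambda-1,\lambda+2\log\lambda]$. Then there is an orthogonal splitting $H=Z\oplus Z'$, with $\dim Z=\lfloor h/2\rfloor$, such that every $f$ with
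\[ \|f\|_\infty\leq1,\qquad\|f-\Pi_Yf\|_2\leq1/\lambda,\qquad\|\Pi_{Z'}f\|_2\leq1/\lambda \]
satisfies $\|\Pi_Hf\|_2\leq C/\sqrt{\log\lambda}$.
\end{lemma}
{\bf Proof} Let $\mathcal K$ be the set of all $f$ satisfying the first two of these three conditions. Let $\xi$ be a standard Gaussian vector in $H$, and put $X=\xi/\sqrt h$. We claim that
\begin{equation}\label{width}
\EE\sup_{f\in\mathcal K}\langle f,X\rangle\leq C/\sqrt{\log\lambda}.
\end{equation}

Let $\rho(x,y)=\EE X(x)X(y)$. Then $|\rho|\leq C_0^2$. Also $\rho(x,\cdot)\in H$, and $\|\rho(x,\cdot)\|_2^2=K_H(x)/h^2\leq C/\lambda$. Hence $\int|\rho(x,y)|^3d\mu(y)\leq C\lambda^{-5/4}$. For $u>0$ put
\[ \Phi(x)=u^{-1}e^{-u^2\rho(x,x)/2}\sinh(uX(x)). \]
The Gaussian moment generating function gives $\EE|\Phi(x)|\leq1/u$. It also shows that $\Psi=\Phi-X$ has covariance
\[ \EE\Psi(x)\Psi(y)=u^{-2}\big(\sinh(u^2\rho)-u^2\rho\big),\qquad\rho=\rho(x,y). \]
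Take $u^2$ to be a small multiple of $\log\lambda$. Then this covariance is at most $\lambda^{1/8}|\rho|^3$ in size. By (\ref{weyl}), the kernel of $\Pi_Y$ is $O(\lambda\log\lambda)$. Therefore
\[ \EE\|\Psi\|_2^2\leq C\lambda^{1/8},\qquad\EE\|\Pi_Y\Psi\|_2^2\leq C\lambda^{-1/8}\log\lambda. \]
For $f\in\mathcal K$ we have $\langle f,X\rangle\leq\|\Phi\|_1+C\|\Pi_Y\Psi\|_2+\lambda^{-1}\|\Psi\|_2$. This proves (\ref{width}).

By (\ref{width}) and Sudakov's inequality, $\Pi_H\mathcal K$ is covered by at most $e^{c_*h/2}$ balls of radius $r=C/\sqrt{\log\lambda}$. So there is a subspace $Z'\subset H$, of dimension $\lceil h/2\rceil$, such that $\|\Pi_{Z'}y\|_2\geq\|y\|_2/2$ for every centre $y$. Then $\|\Pi_Hf\|_2\leq3r+2\|\Pi_{Z'}f\|_2$ for all $f\in\mathcal K$, and the lemma follows.

\bigskip
To realize such a splitting spectrally, we need two facts about a round sphere $S$. Let its radius be a fixed positive integer $q$. Write its metric as
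\[ dy^2+q^2\cos^2(y/q)\,d\alpha^2, \]
where $y$ is the signed distance from the equator. By the \emph{frequencies} of a function we mean the integers $m$ for which $e^{im\alpha}$ occurs in its expansion. Let $\mathcal H_k$ be the space of spherical harmonics of degree $k$, with eigenvalue $\Lambda=k(k+1)/q^2$. From now on, $k$ is large, ``negligible'' refers to $k$, and the exponent in $k^C$ is an absolute constant, which may change from line to line.

\begin{lemma}\label{sphere}
(a) Say $A$ is a symmetric operator on $\mathcal H_k$, with $\|A\|\leq1$. Then there is a polynomial $\phi$, of degree at most $2k$, with $\|\phi\|_\infty\leq k^C$ and
\[ \Pi_{\mathcal H_k}(\phi f)=Af\qquad(f\in\mathcal H_k). \]
Every frequency of $\phi$ is a difference of two frequencies occurring in the range of $A$.

\noindent(b) Say $0<y_1<y_2<\pi q/2$, and $\cos(y_1/q)<\beta<1$. Suppose that $u$ is smooth, that $\|u\|_2\leq k^C$, and that all frequencies of $u$ satisfy $|m|\geq\beta k$. If $(\Delta-\Lambda)u$ is negligible in $L^2(|y|>y_1)$, then $u$ is negligible in $H^1(|y|>y_2)$.
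\end{lemma}
{\bf Proof} (a) The map $\phi\mapsto\Pi_{\mathcal H_k}\phi\,\Pi_{\mathcal H_k}$ commutes with rotations. It sends $\bigoplus_{j=0}^k\mathcal H_{2j}$ into the symmetric operators on $\mathcal H_k$, and both spaces have dimension $(k+1)(2k+1)$. Give the second space the Hilbert--Schmidt norm. By Schur's lemma, the map is a multiple of an isometry on each $\mathcal H_{2j}$, and the images are mutually orthogonal. Adams's formula for the Legendre polynomials \cite{Ad} states that
\[ \frac12\int_{-1}^1P_k^2P_{2j}=\frac{b_j^2\,b_{k-j}}{(2k+2j+1)\,b_{k+j}},\qquad b_j=4^{-j}\binom{2j}j. \]
The right side is at least $k^{-C}$. Testing on zonal functions, we see that each of the multiples is at least $k^{-C}$. So the map is invertible, and its inverse has norm at most $k^C$. The inverse commutes with rotations about the axis, which gives the assertion about frequencies.

(b) Let $\chi=\chi(y)$ be a smooth cutoff supported in $|y|>y_1$. On its support, $m^2/(q^2\cos^2(y/q))\geq(1+c)\Lambda$ for each frequency $m$ of $u$. Hence
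\[ c'\big(\|\nabla(\chi u)\|_2^2+k^2\|\chi u\|_2^2\big)\leq\langle(\Delta-\Lambda)\chi u,\chi u\rangle=\langle(\Delta-\Lambda)u,\chi^2u\rangle+\|\chi'u\|_2^2. \]
Apply this to any fixed number of nested cutoffs, all equal to $1$ on $|y|\geq y_2$. Each step gains a factor $C/k$, and (b) follows.

\bigskip
By a \emph{belt} in $(M,g)$ we mean an annulus $(-y_0,y_0)\times\RR/2\pi\ZZ$, with $y_0<\pi q/2$, on which
\[ g=dy^2+\cos^2(y/q)\,d\vartheta^2. \]
On putting $\vartheta=q\alpha$, we identify functions on the belt with those functions on the zone $|y|<y_0$ of $S$ whose frequencies are multiples of $q$. Neighbourhoods of metrics are taken in the $C^\infty$ topology, and a subscript indicates which metric is used to define $E(I)$.

\begin{proposition}\label{step}
Suppose that $(M,g)$ contains a belt. Then there exists $c>0$ as follows.

Let $\mathcal U$ be a neighbourhood of $g$. Then, for arbitrarily large $\lambda$, there is a metric $g'\in\mathcal U$, equal to $g$ off the belt, with the following property. For all $g''$ in some neighbourhood of $g'$, and all $1\leq W\leq\log\lambda$, every real or complex orthonormal basis of $E_{g''}(\lambda,\lambda+W]$ has an element $f$ with
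\[ \|f\|_\infty\geq c\sqrt{(\log\lambda)/W}. \]
\end{proposition}
{\bf Proof} Put $\lambda=\sqrt\Lambda$. Fix $a>0$ with $1-2a>\cos(y_0/4q)$. Let $H_0\subset\mathcal H_k$ consist of the real harmonics whose frequencies are multiples of $q$ and satisfy $|m|\geq(1-a)k$. Then $\dim H_0\geq ck$. By Lemma \ref{sphere}(b), the unit vectors of $H_0$ are negligible in $H^1(|y|>y_0/3)$.

Fix $\chi\in C_c^\infty(-y_0,y_0)$, with $0\leq\chi\leq1$, equal to $1$ for $|y|\leq y_0/2$. Up to a negligible error, the map $f\mapsto\sqrt q\,\chi f$ is an isometry of $H_0$ onto a space $H$ of functions on $M$. This space satisfies the hypotheses of Lemma \ref{avoid}, with $C_0$ independent of $k$. Indeed, the bound on $K_H$ follows from the addition formula, and the $L^3$ bound is Sogge's inequality $\|f\|_3\leq Ck^{1/12}\|f\|_2$ for $f\in\mathcal H_k$ \cite{So}.

Let $H=Z\oplus Z'$ be the splitting given by Lemma \ref{avoid}. Let $Z_+\subset H_0$ correspond to $Z$, and let $Z_-$ be its orthogonal complement in $H_0$. Then $Z_-$ corresponds to $Z'$, up to a negligible error. Apply Lemma \ref{sphere}(a) to $A=\Pi_{Z_+}-\Pi_{Z_-}$. The frequencies of the resulting $\phi$ are multiples of $q$, so we may put
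\[ g'=(1-s\chi\phi)g,\qquad s=k^{-N}. \]
We fix $N$ large, depending on $\mathcal U$ and on the absolute exponents below. By Bernstein's inequality, $g'\in\mathcal U$ for large $k$. Its Laplacian is $\Delta'=(1-s\chi\phi)^{-1}\Delta$.

Say $f\in Z_\pm$ is a unit vector. Then $(\phi\mp1)f$ is orthogonal to $\mathcal H_k$, so on $S$ we can solve
\[ (\Delta-\Lambda)u=(\phi\mp1)f,\qquad u\perp\mathcal H_k,\qquad\|u\|_2\leq k^C. \]
Each frequency of $u$ is either a frequency of $f$ or a sum of three frequencies of $H_0$. It is therefore a multiple of $q$, of size at least $(1-2a)k$. By Lemma \ref{sphere}(b), $u$ is negligible in $H^1(|y|>y_0/2)$. A direct calculation shows that the terms of order $0$ and $1$ in $s$ cancel in
\[ \big(\Delta-\Lambda(1\pm s)(1-s\phi)\big)(f-s\Lambda u). \]
Hence $\tilde f=\chi(f-s\Lambda u)$ satisfies
\begin{equation}\label{quasi}
\|(\Delta'-\Lambda(1\pm s))\tilde f\|_2\leq s^2k^C.
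\end{equation}
Since $H_0$ has finite dimension, (\ref{quasi}) persists, with a larger $C$, for all $g''$ in a neighbourhood of $g'$. We take this neighbourhood so small that $\|g''-g\|_{C^3}\leq sk^C$ on it. The inner products defined by $g$ and $g''$ then agree up to a relative error $sk^C$. Below, projections are taken with respect to $g$.

Let $V=E_{g''}(\lambda,\lambda+W]$. By (\ref{quasi}), $\tilde f$ lies within $sk^C$ of the span of those eigenfunctions of $g''$ whose eigenvalues are within $s\Lambda/2$ of $\Lambda(1\pm s)$. For the upper sign this span lies in $V$. For the lower sign it is orthogonal to $V$. Thus
\begin{equation}\label{cut}
\dist(z,V)\leq sk^C\|z\|_2\quad(z\in Z),\qquad\|\Pi_{Z'}f\|_2\leq sk^C\|f\|_2\quad(f\in V).
\end{equation}

Next, let $e\in V$ be a normalized eigenfunction of $g''$, with eigenvalue $\lambda_e^2$. By elliptic regularity, $\|(\Delta-\lambda_e^2)e\|_2\leq sk^C$. There are $O(k^2)$ such $e$ in a basis of $V$. Consequently
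\begin{equation}\label{near}
\|f-\Pi_{E_g[\lambda-1,\lambda+W+1]}f\|_2\leq sk^C\|f\|_2\qquad(f\in V).
\end{equation}
In particular this projection is injective on $V$, so $\dim V\leq CW\lambda$ by (\ref{weyl}).

Now let $\{f_j\}$ be an orthonormal basis of $V$, and let $B=\max_j\|f_j\|_\infty$. Then $B$ is bounded below. By (\ref{cut}) and (\ref{near}), Lemma \ref{avoid} applies to the real and imaginary parts of $f_j/B$. It gives $\|\Pi_Zf_j\|_2\leq CB/\sqrt{\log\lambda}$. By the first inequality in (\ref{cut}), then,
\[ c\lambda\leq\tfrac12\dim Z\leq\sum_j\|\Pi_Zf_j\|_2^2\leq\frac{CW\lambda B^2}{\log\lambda}. \]
The constants here depend only on $g$ and the belt. This proves the proposition.

\begin{theorem}\label{main2}
Say $W,B:[2,\infty)\to[1,\infty)$ satisfy $W(\lambda)B(\lambda)^2=o(\log\lambda)$. Then every closed connected surface has a smooth metric with the following property. There is a sequence $\lambda_j\to\infty$ such that every real or complex orthonormal basis of $E(\lambda_j,\lambda_j+W(\lambda_j)]$ has an element $f$ with $\|f\|_\infty>B(\lambda_j)$.

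In particular, if $1\leq W(\lambda)=o(\log\lambda)$, there is a smooth metric for which the spaces $E(\lambda,\lambda+W(\lambda)]$ do not have uniformly bounded orthonormal bases.
\end{theorem}
{\bf Proof} Start with a metric $g_0$ which contains a flat cylinder of circumference $2\pi$. In the cylinder, choose infinitely many disjoint bands. We construct metrics $g_j$, flat on all bands after the $j$th, together with closed neighbourhoods $\mathcal U_j$ of $g_j$. These will be nested, and their diameters will tend to $0$ in a complete metric for the $C^\infty$ topology. Let $\mathcal U_0$ be a small closed neighbourhood of $g_0$.

Suppose that $g_{j-1}$ and $\mathcal U_{j-1}$ have been chosen. As $q\to\infty$, $\cos^2(y/q)\to1$ in $C^\infty$. So, by changing $g_{j-1}$ on the $j$th band only, we can obtain a metric which contains a belt in that band and lies in the interior of $\mathcal U_{j-1}$. Apply Proposition \ref{step} to this metric. Choose $\lambda=\lambda_j\geq j$ so large that $W(\lambda_j)\leq\log\lambda_j$ and
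\[ c\sqrt{(\log\lambda_j)/W(\lambda_j)}>B(\lambda_j). \]
Let $g_j$ be the resulting metric $g'$. Let $\mathcal U_j\subset\mathcal U_{j-1}$ be a closed neighbourhood of $g_j$, of diameter at most $2^{-j}$, on which the conclusion of the proposition holds. The limit of the $g_j$ is a smooth metric lying in every $\mathcal U_j$, and so it has the required property.

For the last assertion, take $B(\lambda)=1+((\log\lambda)/W(\lambda))^{1/4}$. This completes the proof.

\end{document}
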